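\documentclass[12pt]{amsart}
\usepackage{amsfonts, amsmath, amsthm, amssymb}

\newtheorem{pro}{Proposition}[section]
\newtheorem{thm}[pro]{Theorem}
\newtheorem{lem}[pro]{Lemma}
\newtheorem{cor}[pro]{Corollary}

\theoremstyle{definition}
\newtheorem{dfn}[pro]{Definition}
\newtheorem{ex}[pro]{Example}

\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\EE}{\mathcal E}
\newcommand{\inter}{\operatorname{int}}

\title[A canonical decomposition in every genus]{A canonical decomposition of 3-manifolds along surfaces of arbitrary genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The thin levels of a strongly irreducible Heegaard-Scharlemann-Thompson (HST) splitting are incompressible, but unlike the tori of the JSJ decomposition they depend on choices. Call a submanifold $A$ of a 3-manifold {\it wide} if it is bounded by non-parallel incompressible surfaces and every handle decomposition of $A$ passes through a surface of genus greater than $6|\chi(A)|+2$. Our main result is that every closed, orientable, irreducible 3-manifold contains a canonical system of disjoint incompressible surfaces, with no restriction on genus, such that no complementary piece contains two disjoint wide submanifolds. The system separates any two such submanifolds, after trimming them without loss of width, by a surface no more complex than any that separated them before.

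We deduce an equivariant theorem in every genus: if both sides of a separating incompressible surface of genus $h$ have width greater than $6h-4$, then every finite group of symmetries preserves an incompressible surface whose components have genus at most $h$. In particular, such a manifold is not a regular cover of a non-Haken manifold. The proof shows that submanifolds with incompressible boundary form a lattice on which the negative of the Euler characteristic is submodular.
\end{abstract}
\maketitle

\section{Introduction}

In the 1970s Jaco and Shalen \cite{js}, and independently Johannson \cite{joh}, showed that a closed, orientable, irreducible 3-manifold contains a system of incompressible tori which every homeomorphism preserves up to isotopy. Meeks and Scott \cite{ms} later showed how to make such tori invariant under a finite group action. In higher genus the standard decomposition is the thin position of Scharlemann and Thompson \cite{st}. It gives an alternating sequence of incompressible {\it thin levels} and strongly irreducible {\it thick levels}. Bachman \cite{bachman} called such a sequence a strongly irreducible HST splitting, and showed how to put it in normal form with respect to a triangulation. These splittings are not unique, however, and a symmetry of the manifold may carry a thin level to a surface that crosses it.

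Some failure of this kind is unavoidable. By Agol's theorem \cite{agol}, a non-Haken hyperbolic manifold has Haken regular covers, and in such a cover no incompressible surface is preserved by the deck group. Positive results in higher genus have therefore needed some additional structure. Przytycki and Schultens \cite{ps} find invariant systems of minimal genus surfaces in a non-zero homology class. For separating surfaces, Lackenby \cite{lackenby}, Li \cite{li} and Bachman \cite{barrier} show that a surface along which the manifold is glued by a sufficiently complicated map is a barrier to other surfaces of low genus. We give a canonical decomposition that needs no hypothesis on homology or on gluing maps, and that applies when the surfaces in question do cross.

An {\it essential region} of $M$ is a compact 3-dimensional submanifold, $X$, whose boundary components are incompressible and pairwise non-parallel. Its {\it complexity} is $|X|=-\chi(X)$, which is $h-1$ when $\partial X$ is connected of genus $h$. Its {\it width}, $w(X)$, is the least $g$ such that $X$ can be built one handle at a time with every boundary component at every stage of genus at most $g$. We call $X$ {\it wide} if $w(X)>6|X|+2$. For example, a thick level in thin position whose genus is much larger than that of the adjacent thin levels gives a wide region (Example \ref{e:hst}). Our main result is as follows.

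\medskip
\noindent {\bf Theorem \ref{t:main}} {\it Every closed, orientable, irreducible 3-manifold $M$ contains an incompressible surface $C(M)$, possibly empty or disconnected, with the following properties.
\begin{enumerate}
\item Every homeomorphism $M\to M'$ takes $C(M)$ to a surface isotopic to $C(M')$.
\item Suppose $A$ and $B$ are disjoint wide regions. Then there are essential regions $A'\subset A$ and $B'\subset B$, with $w(A')\ge w(A)$ and $w(B')\ge w(B)$, and an essential region $X$ with $\partial X\subset C(M)$, such that $A'$ is isotopic into $X$ and $B'$ is isotopic off $X$. Moreover, $|X|\le |Y|$ for every essential region $Y$ that contains $A$ and misses $B$.
\item No component of $M\setminus C(M)$ contains two disjoint wide regions.
\end{enumerate}}
\medskip

A single surface, $C(M)$, serves for all complexities at once. It gives an equivariant theorem in arbitrary genus, and a condition under which the Haken property descends from a cover.

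\medskip
\noindent {\bf Theorem \ref{t:equivariant}} {\it Suppose a finite group acts smoothly on a closed, orientable, irreducible 3-manifold $M$, and $M$ contains disjoint wide regions $A$ and $B$. Then $M$ contains a non-empty invariant incompressible surface, each component of which has genus at most $\min\{|A|,|B|\}+1$.}

\medskip
\noindent {\bf Corollary \ref{c:descent}} {\it Let $M$ be a finite regular cover of a closed, orientable, irreducible, non-Haken 3-manifold. Then every connected, separating, incompressible surface of genus $h$ in $M$ bounds a submanifold of width at most $6h-4$.}
\medskip

The threshold $6|X|+2$ in Theorem \ref{t:main} is best possible when $|X|=0$ (Example \ref{e:sharp}). We do not know the best coefficient of $|X|$. We also stress that $C(M)$ can be empty when $M$ is Haken, as it must be for the covers mentioned above.

The proof brings to 3-manifolds the {\it tangles} of Robertson and Seymour \cite{rs10}, which describe the highly connected parts of a graph. The main points, and their sources, are these.

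\begin{itemize}
\item We show that isotopy classes of essential regions form a lattice on which $|\cdot|$ is submodular (Theorem \ref{t:lattice}). This is a 3-dimensional counterpart of the essential intersection of subsurfaces \cite{jaco}, and its proof uses the methods of Waldhausen \cite{wald}.

\item The lattice is not distributive, because a surface can cut a region into handlebodies, which the lattice does not see. We therefore give a tangle axiom that takes into account how much of the cutting surface lies inside the region being cut. We then prove that every wide region contains a tangle (Theorem \ref{t:tangle}). The device of bounding the boundary of a region while cutting it down comes from \cite{rs13}.

\item We separate all tangles by one canonical nested family (Theorem \ref{t:tree}). Canonical theorems of this type are due to Carmesin, Diestel, Hundertmark and Stein \cite{cdhs} for graphs, and to Diestel, Hundertmark and Lemanczyk \cite{dhl} in an abstract setting. Section \ref{s:tree} follows their strategy. We give the whole argument, since our lattice is in general infinite.
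\end{itemize}

Width parameters of graphs were compared with thin position by Husz\'ar, Spreer and Wagner \cite{hsw}. Lunel and de Mesmay \cite{ldm} used a version of tangles for spheres in $S^3$ to bound the treewidth of knot diagrams from below. Neither work addresses canonical decompositions.

\section{Background material.}

Throughout, $M$ is a closed, connected, orientable, irreducible 3-manifold. We work in the smooth category, and isotopies are ambient. An {\it incompressible surface} in $M$ is a closed, orientable, embedded surface, possibly empty or disconnected, each component of which has positive genus and is $\pi_1$-injective. A {\it product} is a manifold $F\times I$, where $F$ is closed, connected and orientable.

\begin{thm}
\label{t:wald}
{\rm [Waldhausen \cite[Lemma 5.3]{wald}]} Let $N$ be a compact, orientable, irreducible 3-manifold, and let $R\subset\partial N$ be a $\pi_1$-injective subsurface. Let $S\neq S^2$ be a connected, two-sided, $\pi_1$-injective, properly embedded surface with $\partial S\subset R$. If $S$ is homotopic into $R$ rel $\partial S$, then $S$ is parallel to a subsurface of $R$.
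\end{thm}

We use three related facts from \cite{wald}. An incompressible surface in a product cuts it into products. Homotopic connected incompressible surfaces are isotopic. If they are also disjoint, then they are parallel. We also use Kneser-Haken finiteness \cite{jaco} in the following form: the number of complementary components of an incompressible surface that are not products is bounded in terms of $M$.

For an incompressible surface $G$, let $T(G)$ be the tree dual to the preimage of $G$ in the universal cover of $M$. The group $\pi_1(M)$ acts on $T(G)$.

\begin{dfn}
Let $F$ and $G$ be transverse incompressible surfaces. A {\it pocket of $F$ over $G$} is a submanifold $P\cong S\times I$, where $S$ is connected, $\partial S\ne\emptyset$ and each interval in $\partial S\times I$ is collapsed to a point, such that
\[S\times\{0\}\subset F \quad\text{and}\quad P\cap G=S\times\{1\}.\]
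If there is no such pocket, then $F$ is {\it tight} with respect to $G$.
\end{dfn}

Given a pocket $P$, an isotopy of $F$ supported near $P$ pushes $F\cap P$ through $G$ and lowers the number of curves of $F\cap G$.

\begin{lem}
\label{l:tight}
Suppose $F$ is tight with respect to $G$.
\begin{enumerate}
\item Every curve of $F\cap G$ is essential on both surfaces.
\item If $F$ can be isotoped off $G$, then $F\cap G=\emptyset$.
\item Any incompressible surface $E$ disjoint from $F$ can be made tight with respect to $G$ by an isotopy supported in $M\setminus F$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) A curve that is inessential on one surface is inessential on both. Choose such a curve bounding a disk $D\subset F$ whose interior misses $G$. It also bounds a disk $D'\subset G$, and $D\cup D'$ bounds a ball, $P$. Each component of $G\setminus D'$ misses $\partial P$ and contains a loop essential in $M$, so it lies outside $P$. Hence $P$ is a pocket.

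(2) Suppose a component $F_0$ of $F$ meets $G$, and let $\widetilde F_0$ be a lift of it to the universal cover. The stabilizer of $\widetilde F_0$ fixes a vertex $v$ of $T(G)$. The preimage of $G$ cuts $\widetilde F_0$ into pieces, each of which determines a vertex of $T(G)$. There are finitely many orbits of pieces, so some piece, $\widetilde S$, is farthest from $v$. Its boundary is non-empty, and lies entirely on the one lift of a component of $G$ that leads toward $v$. The stabilizer of $\widetilde S$ preserves this lift. The lifts and their complementary components are contractible, so the image $S$ of $\widetilde S$ is homotopic rel boundary into the boundary of $M$ cut along $G$. Theorem \ref{t:wald} now gives a pocket.

(3) Among all such isotopies choose one that makes $E$ transverse to $G$ with the fewest curves of intersection. Suppose $P$ is a pocket of $E$ over $G$. By (1), any component of $F\cap P$ is $\pi_1$-injective. It is not closed, since $P$ is a handlebody, and its boundary lies in $P\cap G$, onto which $P$ deformation retracts. By Theorem \ref{t:wald} it cuts off a pocket of $F$ over $G$. Hence $F\cap P=\emptyset$, and pushing $E$ across $P$ contradicts our choice.
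\end{proof}

Taking $F=\emptyset$ in (3) shows that any incompressible surface can be made tight with respect to any other. Finally, we will need least area surfaces in Section \ref{s:main}.

\begin{thm}
\label{t:fhs}
{\rm [Schoen-Yau \cite{sy}, Freedman-Hass-Scott \cite{fhs}]} Give $M$ a Riemannian metric. Every connected incompressible surface is homotopic to a map of least area. Such a map is either an embedding or a double cover of an embedded one-sided surface. If two connected incompressible surfaces can be made disjoint, then any least area maps homotopic to them have disjoint or equal images.
\end{thm}

\section{HST splittings and width}

\begin{dfn}
A {\it region} is a compact 3-dimensional submanifold $X\subset M$ whose boundary is incompressible. We allow $X$ to be disconnected, empty, or all of $M$. The closure of $M\setminus X$ is denoted $X^*$. A region is {\it essential} if no component of $X$ or $X^*$ is a product. Equivalently, no two components of $\partial X$ are parallel.
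\end{dfn}

For any compact 3-manifold $Z$ we write
\[|Z|=-\chi(Z)=-\tfrac12\chi(\partial Z).\]
If $X$ is a region, then $|X|=|X^*|\ge0$.

\begin{dfn}
Build a compact 3-manifold $Z$ from the empty set by attaching handles one at a time, with indices in any order. Record the largest genus of any boundary component at any stage. The {\it width}, $w(Z)$, is the least value of this number over all such constructions. We set $w(\emptyset)=0$. An essential region $X$ is {\it wide} if $w(X)>6|X|+2$.
\end{dfn}

We will use the following observation twice. Suppose $S$ is a compact, connected surface, and $S\times I$ is attached to a 3-manifold along $S\times\partial I$. This can be done with one 1-handle, followed by 2-handles and at most one 3-handle. Only the 1-handle can raise the largest genus of a boundary component.

\begin{ex}
\label{e:hst}
Recall that an HST splitting is a sequence of disjoint surfaces $\{F_i\}$ in which each thick level, $F_{2j+1}$, is a Heegaard surface for the submanifold between the thin levels $F_{2j}$ and $F_{2j+2}$ \cite{bachman}. In thin position the thin levels are incompressible \cite{st}. Suppose the submanifold $Z$ between two consecutive thin levels is connected and essential, and that its thick level has genus $g$. Suppose also that $Z$ cannot be built on the lower thin level using only surfaces whose components have genus less than $g$.

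One way to build $Z$ on the lower thin level is to build a smaller copy of $Z$ from nothing, and then join it to each component $S$ of that level by $S\times I$. Hence $g\le\max\{w(Z),2|Z|+2\}$. So if $g>6|Z|+2$, then $Z$ is wide.
\end{ex}

\begin{ex}
\label{e:distance}
Suppose $W$ has connected boundary of genus $h\ge1$, and a Heegaard splitting of genus $g>6h-4$ and distance greater than $2g$. Then $W$ has no closed essential surface and no Heegaard surface of genus less than $g$ \cite{hartshorn, sto}, so $w(W)=g$ by \cite{st}. Thus $W$ is wide in any manifold in which it is a region, whatever the gluing map.
\end{ex}

\begin{ex}
\label{e:cross}
Take $W$ as in Example \ref{e:distance}, with $h$ even, and cut $\partial W$ into two homeomorphic halves along a curve. Glue four copies $W_1,\dots,W_4$ cyclically around this curve, each to the next along one of the halves. An amalgam of one-ended groups over an infinite subgroup is one-ended, so the union of two or three consecutive copies has incompressible boundary. Hence the $W_i$ are wide regions, and $X=W_1\cup W_2$ and $Y=W_2\cup W_3$ are bounded by incompressible surfaces of genus $h$. A rotation of order four takes $X$ to $Y$.

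The surfaces $\partial X$ and $\partial Y$ cannot be made disjoint. If they could, then some $W_i$ would be isotopic into both $Y$ and $Y^*$, contrary to Lemma \ref{l:both} below. So a surface that separates wide regions need not belong to any invariant system, and the content of Theorem \ref{t:main} is that it can be replaced by one that does.
\end{ex}

\section{The lattice of essential regions}

\begin{dfn}
Let $\LL$ be the set of isotopy classes of essential regions in $M$, and let $\LL_k$ consist of those $X$ with $|X|\le k$. We write $X\le Y$ if $X$ can be isotoped into the interior of $Y$.
\end{dfn}

This relation is reflexive and transitive, and $X\le Y$ if and only if $Y^*\le X^*$.

\begin{lem}
\label{l:height}
The relation $\le$ is a partial order on $\LL$, and the lengths of its chains are bounded.
\end{lem}

\begin{proof}
Suppose $X_0\le X_1\le\dots\le X_n$, with consecutive terms not isotopic. Choose representatives with $X_i\subset\inter X_{i+1}$. A product component of $X_{i+1}\cap X_i^*$ has one boundary component on $\partial X_i$ and one on $\partial X_{i+1}$, since otherwise it would be a component of $X_{i+1}$ or of $X_i^*$. If all components were products, then $X_i$ would be isotopic to $X_{i+1}$. So $\bigcup_i\partial X_i$ has at least $n$ complementary components that are not products, and Kneser-Haken finiteness bounds $n$. Antisymmetry follows by considering the sequence $X\le Y\le X\le Y\le\cdots$.
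\end{proof}

\begin{lem}
\label{l:both}
Let $X$ be a region. A non-empty connected region $Q$ that is isotopic into both $X$ and $X^*$ is a product.
\end{lem}

\begin{proof}
The group $\pi_1(Q)$ fixes two different vertices of $T(\partial X)$, so it fixes an edge. It is therefore a subgroup of a closed orientable surface group. It has finite index, because it contains the fundamental group of a component of $\partial Q$. Since $Q$ is irreducible and orientable, it is a product \cite[Theorem 10.6]{hempel}.
\end{proof}

Now let $X$ and $Y$ be essential regions, with $\partial X$ tight with respect to $\partial Y$, and put $Z=X\cap Y$. By Lemma \ref{l:tight}(1) the surface $X\cap\partial Y$ is $\pi_1$-injective in $X$, so the components of $Z$ are $\pi_1$-injective in $M$. Each component of $\partial Z$ contains a loop that is essential in $M$. It follows that $\partial Z$ contains no sphere and that $Z$ is irreducible.

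Compress $\partial Z$ into $Z$ as far as possible, discard all balls, and push what remains into $\inter Z$. We call the result the {\it core} of $Z$ (see \cite{bonahon}). By the loop theorem it is a region. The manifold $Z$ is recovered from its core by attaching 1-handles and adding components that are handlebodies of positive genus. Any region in $\inter Z$ can be isotoped off the compressing disks, and hence into the core.

Let $X\wedge Y$ be the union of those components of the core that are not products. Then
\begin{equation}
\label{e:core}
|X\wedge Y|\le|X\cap Y|.
\end{equation}

\begin{lem}
\label{l:meet}
The region $X\wedge Y$ is essential, and is the greatest lower bound of $X$ and $Y$ in $\LL$. In particular, its isotopy class does not depend on the choices made.
\end{lem}

\begin{proof}
No component of $X\wedge Y$ is a product. Suppose a component $P$ of $(X\wedge Y)^*$ is. Each boundary component of the core is joined to $\partial Z$ by a compression body outside the core, so $P$ meets $X^*$ or $Y^*$. Both are disjoint from $X\wedge Y$, so $P$ contains a whole component of one of them. That component is then a product, a contradiction. Thus $X\wedge Y$ is essential. It is clearly a lower bound.

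Suppose $Q\in\LL$ satisfies $Q\le X$ and $Q\le Y$. Place $Q$ in $\inter X$. By Lemma \ref{l:tight}(3) we may make $\partial Q$ tight with respect to $\partial Y$ while keeping $Q$ in $\inter X$. By Lemma \ref{l:tight}(2), $\partial Q$ now misses $\partial Y$.

It may be that $Q$ contains a component $S$ of $\partial Y$. Since $Q\le Y$, the surface $S$ is isotopic into $Q^*$. So the stabilizer of a lift of $S$ fixes the vertex of $T(\partial Q)$ containing that lift, and also some other vertex. It therefore fixes an edge at the first vertex, which means that $S$ is homotopic within $Q$ into $\partial Q$. By Theorem \ref{t:wald} it is parallel into $\partial Q$, and we may shrink $Q$ past it. After finitely many such steps $Q$ misses $\partial Y$.

By Lemma \ref{l:both}, no component of $Q$ lies in $Y^*$. So $Q\subset\inter Z$, and we may isotope $Q$ into the core. No component of $Q$ lies in a product, as it would then be a product itself. Hence $Q\le X\wedge Y$.
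\end{proof}

\begin{thm}
\label{t:lattice}
$\LL$ is a lattice of finite height, with meet $X\wedge Y$ and join $X\vee Y=(X^*\wedge Y^*)^*$. For all $X,Y\in\LL$ we have $X\wedge X^*=\emptyset$ and
\[|X\wedge Y|+|X\vee Y|\le|X|+|Y|.\]
\end{thm}

\begin{proof}
Everything but the inequality follows from the last three Lemmas. Make $\partial X$ tight with respect to $\partial Y$. The curves of intersection cut $\partial X\cup\partial Y$ into pieces, and each piece lies in the boundary of exactly one of $X\cap Y$ and $X^*\cap Y^*$. So
\begin{equation}
\label{e:modular}
|X\cap Y|+|X^*\cap Y^*|=|X|+|Y|.
\end{equation}
Now apply (\ref{e:core}) to both terms on the left.
\end{proof}

The lattice need not be distributive. Let $M=\Sigma\times S^1$, where $\Sigma$ has genus two, and let $X$ be the preimage of a pair of pants bounded by three non-separating curves. If $\partial Y$ is a separating vertical torus that cuts $X$ into solid tori, then $X\wedge Y=X\wedge Y^*=\emptyset$. To control what is lost in such a cut we measure its size.

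\begin{dfn}
For $X,Y\in\LL$, let $c(Y,X)$ be the least value of $-\frac12\chi(X\cap\partial Y)$ over all representatives for which $\partial X$ is tight with respect to $\partial Y$.
\end{dfn}

Note that $c(Y,X)=c(Y^*,X)\ge0$. For any tight representatives we have
\begin{equation}
\label{e:cut}
|X\cap Y|+|X\cap Y^*|=|X|-\chi(X\cap\partial Y)\ge|X|+2c(Y,X).
\end{equation}

\begin{lem}
\label{l:c}
Let $X,X',Y\in\LL$.
\begin{enumerate}
\item $c(Y,X)+c(Y,X^*)\le|Y|$.
\item $|X\wedge Y|\le|X|+c(Y,X)$.
\item If $X'\le X$, then $c(Y,X')\le c(Y,X)$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose representatives that realize $c(Y,X)$. Part (1) holds because $\partial Y$ is the union of $X\cap\partial Y$ and $X^*\cap\partial Y$. Part (2) follows from (\ref{e:core}), since $\partial(X\cap Y)$ consists of $X\cap\partial Y$ and a subsurface of $\partial X$ bounded by essential curves. For (3), place $X'$ in $\inter X$ and use Lemma \ref{l:tight}(3) to make $\partial X'$ tight with respect to $\partial Y$. Then $X'\cap\partial Y$ is a subsurface of $X\cap\partial Y$ bounded by essential curves.
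\end{proof}

The next Lemma says that what is lost in a small cut has small width.

\begin{lem}
\label{l:glue}
For all $X,Y\in\LL$,
\[w(X)\le\max\big\{w(X\wedge Y),\ w(X\wedge Y^*),\ |X|+2c(Y,X)+2\big\}.\]
\end{lem}

\begin{proof}
Choose representatives that realize $c(Y,X)$, and put $m=|X|+2c(Y,X)$. Let $Z$ be $X$ cut open along $X\cap\partial Y$. Then $Z$ is the disjoint union of $X\cap Y$ and $X\cap Y^*$, and $|Z|=m$. We build $X$ in four stages.

First build $X\wedge Y$ and $X\wedge Y^*$, each in a way that realizes its width.

Second, build the product components of the two cores. If $F$ has genus $g$, then $F\times I$ is a handlebody of genus $2g$ with one 2-handle attached, and $2g=|F\times I|+2\le m+2$.

Third, attach 0-handles and 1-handles to obtain $Z$. No genus met at this stage exceeds the largest genus of a component of $\partial Z$. That is at most $m+1$, since $\partial Z$ contains no sphere.

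Finally, restore $S\times I$ for each component $S$ of $X\cap\partial Y$ in turn. Let $Z'$ be the manifold just before one of these steps. Each earlier step changed $|\cdot|$ by the Euler characteristic of a component of $X\cap\partial Y$, which is at most zero, so $|Z'|\le m$. The boundary of $Z'$ is assembled from subsurfaces of $\partial X$ and $\partial Y$ bounded by essential curves, so it contains no sphere. After the one 1-handle of $S\times I$ is attached, every boundary component therefore has genus at most $|Z'|+2\le m+2$. The remaining handles of $S\times I$ do not raise the genus.
\end{proof}

\section{Tangles}

A tangle picks a ``large'' side for every separating surface of low complexity, in such a way that two small sides never cover a large one. (The word is used as in \cite{rs10}, and has nothing to do with tangles in knot theory.)

\begin{dfn}
\label{d:tangle}
Let $k\ge0$ be an integer. A {\it tangle of order $k$} is a set $\tau\subset\LL_k$ such that
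\begin{enumerate}
\item $\emptyset\notin\tau$, and for each $X\in\LL_k$ exactly one of $X$ and $X^*$ is in $\tau$.
\item Suppose $X\in\tau$ and $Y\in\LL$ satisfy $c(Y,X)\le k$. If $Z_1,Z_2\in\LL_k$ satisfy $X\wedge Y\le Z_1$ and $X\wedge Y^*\le Z_2$, then $Z_1\in\tau$ or $Z_2\in\tau$.
\end{enumerate}
\end{dfn}

There is no bound on $|Y|$ in condition (2). This is what will allow us to treat tangles of different orders together.

\begin{lem}
\label{l:basic}
Let $\tau$ be a tangle of order $k$, and let $X\in\tau$.
\begin{enumerate}
\item If $X\le Z$ and $|Z|\le k$, then $Z\in\tau$.
\item If $Y\in\tau$ and $|X\wedge Y|\le k$, then $X\wedge Y\in\tau$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), apply Definition \ref{d:tangle}(2) with $Y=M$, $Z_1=Z$ and $Z_2=\emptyset$. For (2), note that $c(Y,X)\le|Y|\le k$, and take $Z_1=X\wedge Y$ and $Z_2=Y^*$.
\end{proof}

\begin{thm}
\label{t:tangle}
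Let $A$ be a wide region, and put $k=|A|$. Then there is a tangle $\tau$ of order $k$, with $A\in\tau$, such that for every $X\in\tau$ there is an essential region $A'\le A\wedge X$ with $w(A')\ge w(A)$.
\end{thm}

\begin{proof}
Call an essential region {\it heavy} if its width is at least $w(A)$. The empty region is not heavy. Since $w(A)>6k+2$, Lemma \ref{l:glue} gives:

\medskip
\noindent {\it Claim 1. If $U$ is heavy, $|U|\le4k$ and $c(Y,U)\le k$, then $U\wedge Y$ or $U\wedge Y^*$ is heavy.}
\medskip

Consider the heavy regions $N\le A$ with $|N|\le3k$. The region $A$ is one of them. By Lemma \ref{l:height} we may choose such an $N$ that is minimal with respect to $\le$.

\medskip
\noindent {\it Claim 2. If $V\le Z$, $|V|\le2k$ and $|Z|\le k$, then $N\wedge V$ and $N\wedge Z^*$ are not both heavy.}
\medskip

Indeed, by Lemma \ref{l:c},
\begin{align*}
|N\wedge V|+|N\wedge Z^*|&\le|V|+c(N,V)+|Z^*|+c(N,Z^*)\\
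&\le3k+c(N,Z)+c(N,Z^*)\\
&\le3k+|N|\le6k.
\end{align*}
So one of the two regions has complexity at most $3k$. If both are heavy, then that one equals $N$, by minimality. The other then lies below both $Z$ and $Z^*$, and so is empty. This contradiction proves Claim 2.

Now define
\[\tau=\{X\in\LL_k \mid N\wedge X\text{ is heavy}\}.\]
Clearly $\emptyset\notin\tau$. Let $X\in\LL_k$. Then $c(X,N)\le k$, so at least one of $X$ and $X^*$ is in $\tau$, by Claim 1. At most one is, by Claim 2 with $V=Z=X$.

Next let $X$, $Y$, $Z_1$ and $Z_2$ be as in Definition \ref{d:tangle}(2). The region $U=N\wedge X$ is heavy, and Lemma \ref{l:c} gives
\[|U|\le|N|+c(X,N)\le4k,\qquad c(Y,U)\le c(Y,X)\le k.\]
By Claim 1, and by symmetry, we may assume that $U\wedge Y=N\wedge(X\wedge Y)$ is heavy. We have $X\wedge Y\le Z_1$ and $|X\wedge Y|\le|X|+c(Y,X)\le2k$. By Claim 2, $N\wedge Z_1^*$ is not heavy. So $Z_1^*\notin\tau$, and therefore $Z_1\in\tau$.

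Thus $\tau$ is a tangle. It contains $A$ because $N\wedge A=N$. For $X\in\tau$ we take $A'=N\wedge X$.
\end{proof}

\section{Separating tangles}
\label{s:tree}

\begin{dfn}
Two elements $X,Y\in\LL$ are {\it nested} if one of $X,X^*$ lies below one of $Y,Y^*$. Otherwise they {\it cross}. A subset of $\LL$ is {\it nested} if its elements are pairwise nested. The {\it corners} of $X$ and $Y$ are
\[X\wedge Y,\quad X^*\wedge Y^*,\quad X\wedge Y^*,\quad X^*\wedge Y.\]
The first two are {\it opposite}, as are the last two.
\end{dfn}

By Theorem \ref{t:lattice}, the complexities of two opposite corners sum to at most $|X|+|Y|$.

\begin{lem}
\label{l:corner}
Suppose $X$ and $Y$ cross, and $Z$ is nested with both. Then $Z$ or $Z^*$ lies below a corner of $X$ and $Y$, and $Z$ is nested with all four corners.
\end{lem}

\begin{proof}
After replacing some of the regions by their complements, we have $Z\le X$, and either $Z\le Y$ or $Z^*\le Y$. The second possibility gives $X^*\le Z^*\le Y$, which is excluded. So $Z\le X\wedge Y$. Each of the other corners lies below $X^*$ or $Y^*$, and hence below $Z^*$.
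\end{proof}

\begin{lem}
\label{l:finite}
Every nested subset of $\LL$ is finite.
\end{lem}

\begin{proof}
Suppose not. There are no infinite chains. So by Ramsey's theorem, after passing to complements if necessary, we find non-empty $X_1,X_2,\dots$ with $X_i\le X_j^*$ whenever $i<j$. Put $J_n=X_1\vee\dots\vee X_n$. Then $J_n\le X_{n+1}^*$, so $X_{n+1}\not\le J_n$. Thus the $J_n$ increase strictly, contrary to Lemma \ref{l:height}.
\end{proof}

\begin{dfn}
Let $\sigma$ and $\tau$ be tangles, possibly of different orders. A region $X$ {\it separates $\sigma$ from $\tau$} if $X\in\sigma$ and $X^*\in\tau$. If there is such a region, then the pair $(\sigma,\tau)$ is {\it separable}, and $d(\sigma,\tau)$ denotes the least complexity of one. A region that separates $\sigma$ from $\tau$ and has this complexity is {\it efficient} for $(\sigma,\tau)$.
\end{dfn}

\begin{thm}
\label{t:tree}
There is a finite nested set $\NN(M)\subset\LL$ that contains an efficient region for every separable pair of tangles, and such that every homeomorphism $M\to M'$ takes $\NN(M)$ to $\NN(M')$.
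\end{thm}

\begin{proof}
We enlarge a set $\NN$ in rounds, starting from $\NN=\emptyset$. Call a separable pair {\it open} if $\NN$ contains no region that is efficient for it. If there is no open pair, then we stop. Otherwise, let $d$ be the least value of $d(\sigma,\tau)$ over all open pairs. This number cannot decrease as $\NN$ grows. At the start of each round the following will hold:
\begin{itemize}
\item $\NN$ is nested, hence finite, and is closed under $X\mapsto X^*$;
\item each member of $\NN$ is efficient for some pair, and has complexity at most $d$.
\end{itemize}

If $(\sigma,\tau)$ is open and $d(\sigma,\tau)=d$, then both tangles have order at least $d$. No member of $\NN$ separates them, as it would be efficient. Hence
\begin{equation}
\label{e:agree}
\sigma\cap\NN=\tau\cap\NN.
\end{equation}
Let $\EE$ be the set of regions of complexity $d$ that are efficient for some open pair and are nested with every member of $\NN$.

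\medskip
\noindent {\it Claim 1. $\EE$ is not empty.}
\medskip

Take an open pair with $d(\sigma,\tau)=d$. Among the regions efficient for it choose one, $Y$, that crosses the fewest members of $\NN$. Suppose $Y$ crosses some $X\in\NN$. By (\ref{e:agree}) we may assume that $X^*\in\sigma\cap\tau$.

If $|X^*\wedge Y|\le d$, then by Lemma \ref{l:basic} the corner $X^*\wedge Y$ is in $\sigma$ and its complement is in $\tau$, so it is efficient for $(\sigma,\tau)$. It is nested with $X$. By Lemma \ref{l:corner} it is also nested with every member of $\NN$ that is nested with $Y$. This contradicts the choice of $Y$, so $|X^*\wedge Y|>d$. Exchanging the roles of $\sigma$ and $\tau$ gives $|X^*\wedge Y^*|>d$.

Make $\partial X$ tight with respect to $\partial Y$. Since $|Y|=d$, it follows from (\ref{e:core}) and (\ref{e:modular}) that
\[|X\cap Y^*|<|X|\quad\text{and}\quad|X\cap Y|<|X|.\]
So $X\wedge Y$ and $X\wedge Y^*$ have complexity less than $|X|$, and $c(Y,X)<|X|$ by (\ref{e:cut}).

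Now $X$ is efficient for some pair $(\alpha,\beta)$, and both of these tangles have order at least $|X|$. By Definition \ref{d:tangle}(2), one of $X\wedge Y$ and $X\wedge Y^*$ is in $\alpha$. Its complement lies above $X^*$, and so is in $\beta$. This contradicts the efficiency of $X$. Hence $Y\in\EE$.

\medskip
\noindent {\it Claim 2. Any two minimal elements of $\EE$ are nested.}
\medskip

Suppose $X$ and $Y$ are minimal and cross. Let them be efficient for the open pairs $(\sigma,\tau)$ and $(\sigma',\tau')$, respectively.

We first show that these four tangles agree on $\NN$. Let $Z\in\NN$. By Lemma \ref{l:corner}, after replacing $Z$ by $Z^*$ if necessary, $Z$ lies below a corner. Then $Z^*$ lies above $X$ or $X^*$, so it belongs to $\sigma$ or to $\tau$. By (\ref{e:agree}) it belongs to both. In the same way it belongs to $\sigma'$ and $\tau'$. Hence any separable pair formed from the four tangles is open.

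Each of the four tangles contains one of $X,X^*$ and one of $Y,Y^*$. We say that it {\it occupies} the corresponding corner. Suppose $K$ is an occupied corner with $|K|\le d$. By Lemma \ref{l:basic}, $K$ belongs to the tangle that occupies it, while $K^*$ belongs to $\sigma$ or to $\tau$. So $K$ separates an open pair. By the choice of $d$ we have $|K|=d$, and $K$ is efficient for that pair. By Lemma \ref{l:corner}, $K\in\EE$. If $K$ is one of the three corners other than $X^*\wedge Y^*$, then it lies below $X$ or $Y$, and by minimality it equals that region. This would make $X$ and $Y$ nested.

So every occupied corner has complexity at least $d$, and the inequality is strict except possibly for $X^*\wedge Y^*$. There are occupied corners on both sides of $X$, and on both sides of $Y$. Hence two opposite corners are occupied. Their complexities sum to more than $2d=|X|+|Y|$, contrary to Theorem \ref{t:lattice}. This proves Claim 2.

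\medskip
To finish the round, add to $\NN$ all the minimal elements of $\EE$, together with their complements. Such elements exist by Claim 1 and Lemma \ref{l:height}, and they are not already in $\NN$. By Claim 2 the two listed properties still hold. The process stops, since otherwise the union over all rounds would be an infinite nested set.

Let $\NN(M)$ be the final set. Its definition involves no choices, and uses only $\le$, $*$, $|\cdot|$ and $c$. These are all preserved by homeomorphisms.
\end{proof}

\section{Finding canonical surfaces.}
\label{s:main}

Consider the isotopy classes of the boundary components of members of $\NN(M)$. There are finitely many, and since $\NN(M)$ is nested, any two have disjoint representatives. By Theorem \ref{t:fhs} they can all be made disjoint at once. (Where a least area map covers a one-sided surface, use the boundary of a small neighborhood of that surface.)

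\begin{dfn}
$C(M)$ is the union of disjoint representatives of these classes, one for each class.
\end{dfn}

The following standard fact shows that $C(M)$ is well defined up to isotopy. It also shows that each $X\in\NN(M)$ has a representative with $\partial X\subset C(M)$.

\begin{lem}
\label{l:unique}
Let $E=E_1\cup\dots\cup E_n$ and $G=G_1\cup\dots\cup G_n$ be incompressible surfaces, each with pairwise non-parallel components. If $E_i$ is isotopic to $G_i$ for every $i$, then $E$ is isotopic to $G$.
\end{lem}

\begin{proof}
Suppose $E_i=G_i$ for all $i<j$, and let $F$ be the union of these surfaces. Then $F$ is disjoint from $G_j$, and hence tight with respect to it. By Lemma \ref{l:tight}, an isotopy supported in $M\setminus F$ makes $E_j$ disjoint from $G_j$. The two now cobound a product. It contains no component of $F$, since none is parallel to $G_j$. So we may isotope $E_j$ to $G_j$ keeping $F$ fixed.
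\end{proof}

\begin{thm}
\label{t:main}
Every closed, orientable, irreducible 3-manifold $M$ contains an incompressible surface $C(M)$, possibly empty or disconnected, with the following properties.
\begin{enumerate}
\item Every homeomorphism $M\to M'$ takes $C(M)$ to a surface isotopic to $C(M')$.
\item Suppose $A$ and $B$ are disjoint wide regions. Then there are essential regions $A'\subset A$ and $B'\subset B$, with $w(A')\ge w(A)$ and $w(B')\ge w(B)$, and an essential region $X$ with $\partial X\subset C(M)$, such that $A'$ is isotopic into $X$ and $B'$ is isotopic off $X$. Moreover, $|X|\le |Y|$ for every essential region $Y$ that contains $A$ and misses $B$.
\item No component of $M\setminus C(M)$ contains two disjoint wide regions.
\end{enumerate}
\end{thm}

\begin{proof}
Part (1) follows from Theorem \ref{t:tree} and Lemma \ref{l:unique}.

For (2), let $\sigma$ and $\tau$ be the tangles that Theorem \ref{t:tangle} provides for $A$ and $B$. Choose $Y$ of least complexity subject to $A\le Y\le B^*$. Both $A$ and $B^*$ are candidates, so $|Y|\le\min\{|A|,|B|\}$. By Lemma \ref{l:basic}(1), $Y\in\sigma$ and $Y^*\in\tau$. So the pair is separable, and Theorem \ref{t:tree} gives an $X\in\NN(M)$ with $X\in\sigma$, $X^*\in\tau$ and $|X|\le|Y|$. By Theorem \ref{t:tangle} there are essential regions $A'\le A\wedge X$ and $B'\le B\wedge X^*$ of the required widths.

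For (3), suppose $A$ and $B$ lie in the same component of $M\setminus C(M)$. Then both lie in $X$, or both lie in $X^*$. In the first case $B'\le X\wedge X^*=\emptyset$, and in the second $A'=\emptyset$. But $A'$ and $B'$ have positive width.
\end{proof}

\begin{ex}
\label{e:sharp}
Let $M=\Sigma\times S^1$, where $\Sigma$ has genus two, and let $A$ and $B$ be the two sides of a separating vertical incompressible torus. Each is built from a solid torus by attaching two thickened annuli, so has width at most two. A boundary torus that is produced without passing through genus two is compressible, so the width is exactly $2=6|A|+2$. Every connected incompressible surface in $M$ is vertical or horizontal, and its isotopy class has infinite orbit under the homeomorphisms of $M$. So no non-empty surface satisfies Theorem \ref{t:main}(1), and the strict inequality in the definition of a wide region is needed.
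\end{ex}

\begin{thm}
\label{t:equivariant}
Suppose a finite group acts smoothly on a closed, orientable, irreducible 3-manifold $M$, and $M$ contains disjoint wide regions $A$ and $B$. Then $M$ contains a non-empty invariant incompressible surface, each component of which has genus at most $\min\{|A|,|B|\}+1$.
\end{thm}

\begin{proof}
Put $h=\min\{|A|,|B|\}+1$. The region $X$ of Theorem \ref{t:main}(2) is neither $\emptyset$ nor $M$, and $|X|\le h-1$. So $C(M)$ has a component $F$ of genus at most $h$.

Give $M$ an invariant metric, and let $f$ be a least area map homotopic to $F$. Each translate of $f$ is a least area map, and by Theorem \ref{t:main}(1) it is homotopic to a component of $C(M)$. By Theorem \ref{t:fhs}, the images of the translates are embedded surfaces, any two of which are disjoint or equal. If they are two-sided, then their union is the required surface. If they are one-sided, take the boundary of a small invariant neighborhood of their union.
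\end{proof}

\begin{cor}
\label{c:descent}
Let $M$ be a finite regular cover of a closed, orientable, irreducible, non-Haken 3-manifold. Then every connected, separating, incompressible surface of genus $h$ in $M$ bounds a submanifold of width at most $6h-4$.
\end{cor}

\begin{proof}
The cover $M$ is irreducible \cite{msy}. The two sides of such a surface are essential regions of complexity $h-1$, and may be shrunk to be disjoint. If both have width greater than $6h-4$, then both are wide. By Theorem \ref{t:equivariant}, the deck group preserves a non-empty incompressible surface. Its image in the quotient is an embedded $\pi_1$-injective surface. The boundary of a regular neighborhood of this image is incompressible, so the quotient is Haken, a contradiction.
\end{proof}

\begin{thebibliography}{CDHS14}

\bibitem[Ago13]{agol} I.~Agol, {\it The virtual Haken conjecture} (with an appendix by I.~Agol, D.~Groves and J.~Manning), Doc. Math. {\bf 18} (2013), 1045--1087.

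\bibitem[Bac03]{bachman} D.~Bachman, {\it Normalizing Heegaard-Scharlemann-Thompson splittings}, arXiv:math/0309049.

\bibitem[Bac13]{barrier} D.~Bachman, {\it Stabilizing and destabilizing Heegaard splittings of sufficiently complicated 3-manifolds}, Math. Ann. {\bf 355} (2013), 697--728.

\bibitem[Bon83]{bonahon} F.~Bonahon, {\it Cobordism of automorphisms of surfaces}, Ann. Sci. \'Ecole Norm. Sup. (4) {\bf 16} (1983), 237--270.

\bibitem[CDHS14]{cdhs} J.~Carmesin, R.~Diestel, F.~Hundertmark and M.~Stein, {\it Connectivity and tree structure in finite graphs}, Combinatorica {\bf 34} (2014), 11--46.

\bibitem[DHL19]{dhl} R.~Diestel, F.~Hundertmark and S.~Lemanczyk, {\it Profiles of separations: in graphs, matroids, and beyond}, Combinatorica {\bf 39} (2019), 37--75.

\bibitem[FHS83]{fhs} M.~Freedman, J.~Hass and P.~Scott, {\it Least area incompressible surfaces in 3-manifolds}, Invent. Math. {\bf 71} (1983), 609--642.

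\bibitem[Har02]{hartshorn} K.~Hartshorn, {\it Heegaard splittings of Haken manifolds have bounded distance}, Pacific J. Math. {\bf 204} (2002), 61--75.

\bibitem[Hem76]{hempel} J.~Hempel, {\it 3-Manifolds}, Ann. of Math. Studies 86, Princeton University Press, 1976.

\bibitem[HSW19]{hsw} K.~Husz\'ar, J.~Spreer and U.~Wagner, {\it On the treewidth of triangulated 3-manifolds}, J. Comput. Geom. {\bf 10} (2019), no.~2, 70--98.

\bibitem[Jac80]{jaco} W.~Jaco, {\it Lectures on three-manifold topology}, CBMS Regional Conference Series 43, Amer. Math. Soc., 1980.

\bibitem[JS79]{js} W.~Jaco and P.~Shalen, {\it Seifert fibered spaces in 3-manifolds}, Mem. Amer. Math. Soc. {\bf 21} (1979), no.~220.

\bibitem[Joh79]{joh} K.~Johannson, {\it Homotopy equivalences of 3-manifolds with boundaries}, Lecture Notes in Math. 761, Springer, 1979.

\bibitem[Lac04]{lackenby} M.~Lackenby, {\it The Heegaard genus of amalgamated 3-manifolds}, Geom. Dedicata {\bf 109} (2004), 139--145.

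\bibitem[Li10]{li} T.~Li, {\it Heegaard surfaces and the distance of amalgamation}, Geom. Topol. {\bf 14} (2010), 1871--1919.

\bibitem[LdM23]{ldm} C.~Lunel and A.~de Mesmay, {\it A structural approach to tree decompositions of knots and spatial graphs}, 39th International Symposium on Computational Geometry, LIPIcs 258, 2023.

\bibitem[MS86]{ms} W.~Meeks and P.~Scott, {\it Finite group actions on 3-manifolds}, Invent. Math. {\bf 86} (1986), 287--346.

\bibitem[MSY82]{msy} W.~Meeks, L.~Simon and S.-T.~Yau, {\it Embedded minimal surfaces, exotic spheres, and manifolds with positive Ricci curvature}, Ann. of Math. {\bf 116} (1982), 621--659.

\bibitem[PS12]{ps} P.~Przytycki and J.~Schultens, {\it Contractibility of the Kakimizu complex and symmetric Seifert surfaces}, Trans. Amer. Math. Soc. {\bf 364} (2012), 1489--1508.

\bibitem[RS91]{rs10} N.~Robertson and P.~Seymour, {\it Graph minors X. Obstructions to tree-decomposition}, J. Combin. Theory Ser. B {\bf 52} (1991), 153--190.

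\bibitem[RS95]{rs13} N.~Robertson and P.~Seymour, {\it Graph minors XIII. The disjoint paths problem}, J. Combin. Theory Ser. B {\bf 63} (1995), 65--110.

\bibitem[ST94]{st} M.~Scharlemann and A.~Thompson, {\it Thin position for 3-manifolds}, Contemp. Math. {\bf 164} (1994), 231--238.

\bibitem[ST06]{sto} M.~Scharlemann and M.~Tomova, {\it Alternate Heegaard genus bounds distance}, Geom. Topol. {\bf 10} (2006), 593--617.

\bibitem[SY79]{sy} R.~Schoen and S.-T.~Yau, {\it Existence of incompressible minimal surfaces and the topology of three dimensional manifolds with non-negative scalar curvature}, Ann. of Math. {\bf 110} (1979), 127--142.

\bibitem[Wal68]{wald} F.~Waldhausen, {\it On irreducible 3-manifolds which are sufficiently large}, Ann. of Math. {\bf 87} (1968), 56--88.

\end{thebibliography}

\end{document}
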